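\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}\newcommand{\cT}{\mathcal T}\newcommand{\cX}{\mathcal X}
\newcommand{\bU}{\mathbf U}\newcommand{\bW}{\mathbf W}\newcommand{\ba}{\mathbf a}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\lambda}\newcommand{\pt}{\partial_t}

\begin{document}

\title[Probabilistic global existence for the Einstein vacuum equations]{Probabilistic small data global existence for the Einstein vacuum equations at scaling super-critical regularity}
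\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove future global existence for the $(3+1)$-dimensional Einstein vacuum equations near a closed Milne model, for small Gaussian initial data at scaling super-critical regularity. For the scale-invariant Gaussian field, which almost surely lies outside the critical space $H^{3/2}$, the solution is also unique and is the limit of its frequency truncated approximations. The proof combines a normal form for transverse-traceless interactions with a concentration of measure argument that decouples the high frequencies from the geometry on which they propagate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For many semilinear wave equations, random initial data launch solutions at regularities below the scaling threshold. Krieger, L\"uhrmann and Staffilani~\cite{KLS} obtained the first global result of this kind for a geometric wave equation, the energy-critical Maxwell-Klein-Gordon system. In this article we prove such a result for the Einstein vacuum equations in $3+1$ dimensions, which are quasilinear.

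Let $(\Sigma,\gamma)$ be a closed, connected, oriented three-manifold of constant curvature $-1$. Unless a subscript indicates otherwise, $\nabla$, $\Delta$, $\tr$, $\dv$ and all norms refer to $\gamma$. The Milne model is the vacuum metric $e^{2t}(-dt^2+\gamma)$. We write nearby metrics as
\[
 \mathbf g=e^{2t}\bigl(-n^2dt^2+g_{ij}(dx^i+X^idt)(dx^j+X^jdt)\bigr),
\]
and the second fundamental form of the time slices as $-e^t(g+\frac12p)$. We set $u=g-\gamma$, $\nu=n-1$ and $U=(u,p)$, and let $\Gamma$ be the difference of the connections of $g$ and $\gamma$.

We impose the constant mean curvature, spatially harmonic gauge of Andersson and Moncrief~\cite{AM1}. Then $\operatorname{Ric}_{\mathbf g}=0$ consists of the evolution equations
\begin{equation}\label{evol}
\left\{\begin{aligned}
 \pt g&=np+\mathcal L_Xg+2\nu g,\\
 \pt p&=\mathcal L_Xp-(n+1)p+n\,pg^{-1}p+2\operatorname{Hess}_gn-2\nu g-2n(\operatorname{Ric}_g+2g),
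\end{aligned}\right.
\end{equation}
the constraint and gauge conditions
\begin{equation}\label{constr}
 R_g+6=\tfrac14|p|_g^2,\qquad \dv_gp=0,\qquad \tr_gp=0,\qquad g^{ij}\Gamma^k_{ij}=0,
\end{equation}
and the elliptic equations for the lapse and the shift
\begin{equation}\label{ell}
\left\{\begin{aligned}
 g^{ab}\nabla_a\nabla_b\nu-3\nu&=\tfrac14n|p|_g^2,\\
 g^{ab}\nabla_a\nabla_bX^k-(\tr_g\gamma)X^k+g^{kj}\gamma_{jl}X^l&=np^{ij}\Gamma^k_{ij}-p^{jk}\nabla_j\nu+g^{jk}\nabla_j\nu.
\end{aligned}\right.
\end{equation}

We measure $U$ in the spaces $\cH^s=H^s\times H^{s-1}$. The scaling-critical exponent is $s=\frac32$. The classical local theory requires $s>\frac52$. Klainerman-Rodnianski~\cite{KR} and Smith-Tataru~\cite{ST} reached $s>2$, see Wang~\cite{Wa} for the present gauge, and the bounded $L^2$ curvature theorem of Klainerman-Rodnianski-Szeftel~\cite{KRS} corresponds to $s=2$. Luk-Rodnianski~\cite{LR} constructed rougher local solutions which have additional regularity in the angular directions. The future stability of the Milne model is due to Andersson-Moncrief~\cite{AM2,AM3}, for $s>\frac52$.

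\subsection{Randomization procedure}

A symmetric two-tensor is transverse-traceless (TT) if its divergence and trace vanish. Let $\Pi$ be the orthogonal projection onto such tensors. It commutes with $\Delta$, so there is an orthonormal basis $\{e_j\}$ of the TT tensors with $-\Delta e_j=\mu_j^2e_j$. Given independent standard Gaussians $\zeta_j,\zeta_j'$ and real coefficients $a_j,b_j$, we set
\begin{equation}\label{data}
 f^\omega=\varepsilon\Bigl(\sum_ja_j\zeta_je_j,\ \sum_jb_j\zeta'_je_j\Bigr),\qquad |a_j|\le\mu_j^{-s-\frac32},\quad |b_j|\le\mu_j^{-s-\frac12}.
\end{equation}
We will see that $f^\omega$ is small with high probability in the Besov space
\[
 \cB=B^s_{8,\infty}\times B^{s-1}_{8,\infty},
\]
which embeds compactly into $C^1\times C^0$ for $s>\frac{11}8$.

For every small pair $f\in\cB$ of TT tensors there is a unique small solution $\cG(f)$ of~\eqref{constr} with $\Pi\cG(f)=f$, see Lemma~\ref{lem:data}. Our initial data are $\cG(f^\omega)$, so all gravitational degrees of freedom are randomized. If equality holds in~\eqref{data}, then Weyl's law gives $\sum\mu_j^{-3}=\infty$. In that case, almost surely, neither $f^\omega$ nor $\cG(f^\omega)$ belongs to $\cH^s$.

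\subsection{Main result}

The random data theory goes back to Bourgain~\cite{Bo} and Burq-Tzvetkov~\cite{BT}. For equations with derivative nonlinearities, the solution is no longer a smoother perturbation of a free wave. Bringmann~\cite{Br} dealt with this by propagating the high frequencies on a low frequency background that is independent of them. This idea is central to the random averaging operators of Deng-Nahmod-Yue~\cite{DNY} and to~\cite{KLS}. For geometric equations see also the work of Bringmann-L\"uhrmann-Staffilani~\cite{BLS} on wave maps in $1+1$ dimensions.

For dyadic $M$, let $U^M$ be the classical solution with the frequency truncated data $\cG(P_{\le M}f^\omega)$. At the regularity of $\cB$, the equations are understood in the form~\eqref{sys} below, where every term is a well-defined distribution.

\begin{theorem}\label{thm:main}
There exist $\delta_*,\varepsilon_*,c_*>0$, depending only on $(\Sigma,\gamma)$, with the following property. Let $\frac32-\delta_*\le s\le\frac32$ and $0<\varepsilon\le\varepsilon_*$, and let $f^\omega$ be as in~\eqref{data}. Then the following holds outside an event of probability at most $\exp(-\varepsilon^{-c_*})$.
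\begin{enumerate}
\item[(i)] Every $U^M$ exists for all $t\ge0$ and satisfies
\begin{equation}\label{decay}
 \|U^M(t)\|_{\cB}\le\varepsilon^{c_*}e^{-t/1000}.
\end{equation}
\item[(ii)] A subsequence of $U^M$ converges in $C^1\times C^0$, uniformly in $t\ge0$, to a future global solution $U$ of the Einstein vacuum equations with data $\cG(f^\omega)$. This solution satisfies~\eqref{decay}.
\item[(iii)] If $s=\frac32$, then the whole sequence converges, and $U$ is the only solution with these data that satisfies~\eqref{decay}.
\end{enumerate}
\end{theorem}

To our knowledge, this is the first global existence result for the Einstein vacuum equations without symmetry at scaling super-critical regularity. Part (iii) gives global well-posedness for data that almost surely miss the critical Sobolev space, in the same way as the data in~\cite{Bo}. For $s<\frac32$ we prove existence and uniform bounds, but we do not prove uniqueness. We have not tried to optimize $\delta_*$.

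The spacetimes in the theorem are future causally geodesically complete. Here geodesics are the integral curves of the Hamiltonian $n\varpi-X\cdot\xi$, where $\varpi=(m^2e^{2t}+|\xi|_g^2)^{1/2}$ and $m\geq 0$. Indeed, \eqref{decay} and~\eqref{Ebound} give $\varpi\lesssim e^t$ along such a curve, and its affine parameter is $\int e^{2t}n\varpi^{-1}\,dt$.

\subsection{Overview of proof ideas}

The task is to control the frequency $\la$ part of the solution in $\cB$. We describe the numerology for $s=\frac32$.

\medskip\noindent{\it Failure of the induction on frequency.}
In~\cite{Br,KLS} the background for the frequency $\la$ data is the solution with data truncated below $\la$. That choice is too inaccurate here. The energy of the frequency $\la$ waves changes the low frequency metric by $\la^{-1}$, and this change shifts their own phases by an amount of order one.

\medskip\noindent{\it A reference solution from concentration of measure.}
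The back-reaction is large, but it hardly depends on the sample. We condition on the frequencies below $L=\la^{1-\kappa}$. The frequency $K$ part of the metric is then a Lipschitz function of the remaining Gaussians, and it fluctuates only by about $K\la^{-5/2}$. Any one typical sample therefore provides a background that is accurate for almost all other samples. Once this background is fixed, the linear evolution of the high frequency data is Gaussian. Its pointwise size follows from the energy estimate and Bernstein's inequality alone, as in~\cite{BL}. No parametrix or Strichartz estimate is needed.

\medskip\noindent{\it The normal form.}
The remaining quadratic terms have size $\la^{-1}$ in $L^2$, and we need better than $\la^{-13/8}$. The interaction of three TT waves vanishes to second order when they are collinear. This is a null structure in the sense of~\cite{KM}, and null structure is also essential in~\cite{KRS}. A normal form in the spirit of Shatah~\cite{Sh} converts it into a gain of $\la^{-2/3}$ on any Lipschitz background. The non-TT components are controlled by the constraints.

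\medskip\noindent{\it Difference estimates below the scaling.}
For $s=\frac32$ the difference of two solutions obeys a log-Lipschitz estimate, which gives uniqueness by the argument of Yudovich~\cite{Yu}. For $s<\frac32$ the estimate loses a power, but only through very low frequencies. We divide the solutions into cells according to their low frequency history, much as with the determining modes of~\cite{FP}. A good unknown of Alinhac type~\cite{Al} gives a Lipschitz estimate within each cell, and the number of cells is small enough for a union bound.

\section{Preliminaries}

\subsection{Global small constants}
We choose $0<\varepsilon_*\ll\eta\ll\kappa\ll1$, and set
\[
 \delta_*=10^{-4}\kappa,\qquad \sigma=s-1,\qquad \beta(t)=\eta e^{-t/1000}.
\]
Implicit constants may depend on $(\Sigma,\gamma)$ and $\kappa$. The dyadic number $\la$ always satisfies $\la\ge\varepsilon^{-1/8}$, unless stated otherwise, so it is large in terms of $\kappa$ and $\eta$. We write $A\lessapprox B$ if $A\lesssim\la^{C\kappa}B$ with a numerical constant $C$.

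\subsection{Frequency projections and function spaces}
On every tensor bundle let $P_{\le K}=\chi(\sqrt{-\Delta}/K)$, where $\chi$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. For dyadic $K$ let $P_K=P_{\le K}-P_{\le K/2}$, with $P_1=P_{\le1}$. We write $\tilde P_K$ for a slightly fattened projection.

These are semiclassical pseudodifferential operators with scalar principal symbols, see~\cite{BGT}. Hence the Euclidean Bernstein, paraproduct and commutator estimates~\cite{BCD} hold up to rapidly decaying tails, which we suppress. The same goes for the lower order terms that come from commuting $P_K$ with $\nabla$. In particular, if $\|\nabla^jc\|_\infty\lesssim_jL^j$ for all $j$ and $K\gtrsim L^{1+\kappa/2}$, then
\begin{equation}\label{local}
 P_K(cv)=P_K(c\tilde P_Kv)+O(K^{-\infty})\|v\|_2 .
\end{equation}

We abbreviate $B^r_q=B^r_{q,\infty}$, with norm $\sup_KK^r\|P_Ka\|_q$. Differences of solutions are measured in $\cX=B^\sigma_2\times B^{\sigma-1}_2$. With $\|V\|_K=K^{\sigma-1}\|V\|_{\cH^1}$ we have $\|V\|_\cX\sim\sup_K\|P_KV\|_K$. For a parameter $J\ge4$ we put
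\[
 D=J^{3-2s}\log J,\qquad \rho_K=1+DK^{-1/8}.
\]

\begin{lemma}
We have
\begin{align}
 \|ab\|_{B^\sigma_2}&\lesssim\|a\|_{B^\sigma_2}\|b\|_{B^\sigma_8},\label{P1}\\
 K^{\sigma-1}\|P_K(ab)\|_2&\lesssim\rho_K\bigl(\|a\|_{B^{\sigma-1}_2}+J^{-2\sigma}\|a\|_{B^\sigma_2}\bigr)\|b\|_{B^\sigma_8},\label{P2}\\
 \|[P_K,c]a\|_2&\lesssim K^{-\sigma}\|c\|_{C^1}\|a\|_{B^{\sigma-1}_2},\label{P3}\\
 \|[P_K,c]a\|_4&\lesssim\|c\|_{B^s_8}\Bigl(K^{-1}\|\tilde P_Ka\|_8+K^{-s}\|P_{\le K}a\|_8+\sum_{K'\ge K}K'^{-s}\|P_{K'}a\|_8\Bigr),\label{P4}\\
 \|P_K(cb)\|_4&\lesssim\|b\|_{B^\sigma_8}\Bigl(\sum_{K'\lesssim K}\|P_{K'}c\|_8+\sum_{K'\ge K}K'^{-\sigma}\|P_{K'}c\|_8\Bigr).\label{P5}
\end{align}
If $P_K$ is replaced by $\nabla^jP_K$, the last three estimates hold with an additional factor $K^j$.
\end{lemma}

\begin{proof}
Since $\sigma>\frac38$, we have $B^\sigma_8\subset L^\infty$, $B^s_8\subset C^1$ and $B^\sigma_2\subset L^{8/3}$. The paraproduct decomposition then gives \eqref{P1} and \eqref{P5}, and all terms in~\eqref{P2} except the high-high interactions. For those we use Bernstein's inequality from $L^{8/5}$ to $L^2$, and obtain
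\[
 K^{\sigma-5/8}\|b\|_{B^\sigma_8}\Bigl(\sum_{K'\le J}K'^{1-2\sigma}\|a\|_{B^{\sigma-1}_2}+\sum_{K'>J}K'^{-2\sigma}\|a\|_{B^\sigma_2}\Bigr).
\]
This gives~\eqref{P2}. For \eqref{P3} and \eqref{P4}, the frequencies $\sim K$ of $a$ are handled by $\|[P_K,c]\|_{L^q\to L^q}\lesssim K^{-1}\|\nabla c\|_\infty$. Lower frequencies of $a$ interact only with $\tilde P_Kc$, and frequencies $K'\gg K$ only with $\tilde P_{K'}c$.
\end{proof}

\subsection{Probability theory}
Let $\zeta$ be a standard Gaussian vector in $\mathbb R^m$. We use the concentration inequality~\cite{Le}: if $\Phi$ is $\ell$-Lipschitz, then $\mathbb P(|\Phi(\zeta)-\mathbb E\Phi(\zeta)|>R\ell)\le2e^{-R^2/2}$.

\begin{lemma}[Concentration on a subset]\label{lem:conc}
Let $S$ be a set, with maps $z\colon S\to\mathbb R^m$ and $\Phi\colon S\to\mathbb R$ such that $|\Phi(a)-\Phi(b)|\le\ell(|z(a)-z(b)|+1)$. Then there is a set $Z\subset\mathbb R^m$ of Gaussian measure at most $2e^{-R^2/2}$ such that $|\Phi(a)-\Phi(b)|\le(2R+1)\ell$ whenever $z(a),z(b)\notin Z$.
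\end{lemma}

\begin{proof}
McShane's extension $\bar\Phi(x)=\inf_a(\Phi(a)+\ell|x-z(a)|)$ is $\ell$-Lipschitz, and $\Phi-\ell\le\bar\Phi\circ z\le\Phi$. Take $Z=\{|\bar\Phi-\mathbb E\bar\Phi|>R\ell\}$.
\end{proof}

\begin{lemma}\label{lem:gauss}
Let $K,R\ge1$. Let $\cT\colon\mathbb R^m\to\cH^1$ be linear, with range at frequencies $\sim K$ and norm at most $AK^{-s-1/2}$. Then $\mathbb P(\|\cT\zeta\|_\cB>CRA)\le2\exp(-R^2K^{3/4})$.
\end{lemma}

\begin{proof}
Let $v$ be the first component of $\cT\zeta$. By Bernstein's inequality, $v(x)$ has standard deviation $\lesssim AK^{-s}$, so $\mathbb E\|v\|_8\lesssim AK^{-s}$. For the same reason, $\|v\|_8$ has Lipschitz constant $\lesssim AK^{-s-3/8}$. Now apply the concentration inequality. The second component is treated in the same way.
\end{proof}

Applying this to each $P_Kf^\omega$, we see that the event $\Omega_0=\{\|f^\omega\|_\cB\le\varepsilon^{1/2}\}$ satisfies $\mathbb P(\Omega_0^c)\lesssim e^{-c/\varepsilon}$.

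\section{The reduced equations}

\subsection{Decomposition of the nonlinearity}
In the harmonic gauge, \cite[Lemma 2.1]{Shi} gives
\begin{equation}\label{ric}
 -2(\operatorname{Ric}_g+2g)=g^{ab}\nabla_a\nabla_bu+2(\tr_g\gamma-2)g-2\gamma+Q_g(\nabla u,\nabla u),
\end{equation}
where $Q_g$ is a linear combination of contractions with $g^{-1}$. Let $\varphi=\log(\det g/\det\gamma)$, so that $\nabla\varphi=g^{ij}\nabla u_{ij}$. By the trace of~\eqref{ric}, the first constraint says that $g^{ab}\nabla_a\nabla_b\varphi+4(\tr_g\gamma-3)$ is quadratic in $(\nabla u,p)$. Note that $\tr_g\gamma-3=-\varphi+O(u^2)$. We treat $\varphi$ as a further unknown, and set
\[
 E=(\nu,X,\varphi),\quad \bU=(U,E),\quad \partial U=(\nabla u,p),\quad y=(u,E,\nabla E),\quad z=(\partial U,\nabla^2E).
\]
Define the operators
\begin{align*}
 \cA[\bU](h,q)&=\bigl(nq+X\cdot\nabla h,\ \nabla_a(ng^{ab}\nabla_bh+X^aq)+2h-2(\tr h)\gamma-2q\bigr),\\
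 \mathcal PE&=\bigl((\Delta-3)\nu,\ (\Delta-2)X-\nabla\nu,\ (\Delta-4)\varphi\bigr),\\
 \cC_gh&=\bigl(g^{ij}\nabla_ih_{jk},\ g^{ij}\nabla_kh_{ij}\bigr).
\end{align*}
Then \eqref{evol}--\eqref{ell} take the form
\begin{equation}\label{sys}
\begin{aligned}
 &\text{(a)}\quad \pt U=\cA[\bU]U+(F_1,F_2), &&\text{(b)}\quad \mathcal PE=F_3,\\
 &\text{(c)}\quad \cC_gu=(\tfrac12\nabla\varphi,\nabla\varphi), &&\text{(d)}\quad \bigl(\nabla_i(g^{ij}p_{jk}),\nabla_k(g^{ij}p_{ij})\bigr)=F_4 .
\end{aligned}
\end{equation}
Here $F_1=g_{aj}\nabla_iX^a+g_{ia}\nabla_jX^a+2\nu g$. Each of $F_2,F_3,F_4$ has the form
\begin{equation}\label{form}
 \Phi_0(y)+\Phi_1(y)z+\Phi_2(y)(\partial U,\partial U)
\end{equation}
with smooth $\Phi_i$. We use the following properties, which can be read off from the equations.
\begin{itemize}
\item $F_3$, $F_4$ and $F_2-2\nabla^2\nu+2\nu\gamma$ vanish to second order at $\bU=0$.
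\item $\nabla^2E$ does not occur in $F_4$, and it occurs in $F_2$ only through the term $2\nabla^2\nu$.
\item The last term of~\eqref{form} in $F_2$ is $n\cQ_g(\partial U,\partial U)$, where $\cQ_g$ is a linear combination of $g$-contractions of $\nabla u\otimes\nabla u$ and $p\otimes p$.
\end{itemize}

We consider solutions with $(U,E)$ locally bounded in time in $\cB\times B^{s+1}_8$, and call them \emph{admissible} on $[0,T]$ if $\|U(t)\|_\cB\le\beta(t)$ there. The operator $\mathcal P$ is elliptic and invertible, and (b) is successively linear in $\nu$, $X$ and $\varphi$. Hence admissible solutions obey
\begin{equation}\label{Ebound}
 \|E\|_{B^{s+1}_8}\lesssim\beta^2,\qquad \|E\|_{H^{r+1}}\lesssim\beta\|U\|_{\cH^r}\quad(r=1,4).
\end{equation}
In particular $\|y\|_{B^s_8}+\|z\|_{B^\sigma_8}+\|\pt u\|_\infty+\|\pt U\|_\cX\lesssim\beta$.

\subsection{Energy estimates}

\begin{lemma}\label{lem:energy}
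Let the coefficients of $\cA$ satisfy $\|(u,\nu,X)\|_{C^1}+\|\pt u\|_\infty\lesssim\beta(t)$. Then
\[
 \|V(t)\|_{\cH^1}\lesssim e^{-(t-t_0)/4}\|V(t_0)\|_{\cH^1}+\int_{t_0}^te^{-(t-t')/4}\|(\pt-\cA)V(t')\|_{\cH^1}\,dt'.
\]
\end{lemma}

\begin{proof}
We use a corrected energy, as in~\cite{AM3}. Let $\mathsf Lh=-\Delta h-2h+2(\tr h)\gamma$. For traceless $h$, the Bochner formula reads $\|\nabla h\|^2=\frac12\|d^\nabla h\|^2+\|\dv h\|^2+3\|h\|^2$. On multiples of $\gamma$ we have $\mathsf L=4-\Delta$. Thus $\mathsf L\ge1$, and for $V=(h,q)$
\[
 \mathsf E=\int_\Sigma|q|^2+g^{ab}\langle\nabla_ah,\nabla_bh\rangle-2|h|^2+2(\tr h)^2+\langle h,q\rangle\sim\|V\|_{\cH^1}^2 .
\]
For $\bU=0$ and $\pt V=\cA V$ we get $\pt\mathsf E=-3\|q\|^2-\langle\mathsf Lh,h\rangle-2\langle h,q\rangle\le-\frac12\mathsf E$. In general, integration by parts adds $O(\beta)\mathsf E$ and the contribution of the source. Since $\beta$ is integrable, Gronwall's inequality finishes the proof.
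\end{proof}

We use the local theory of~\cite{AM1} in the following form. Data in $\cH^4$ that satisfy~\eqref{constr} and are small in $C^1\times C^0$ launch a unique local solution of \eqref{evol}--\eqref{ell} in $C_t\cH^4$. It depends continuously on the data, and it can be continued as long as it stays small in $C^1\times C^0$ and bounded in $\cH^4$.

For an admissible solution, \eqref{Ebound} gives $\|(F_1,F_2)\|_{\cH^r}\lesssim\beta\|U\|_{\cH^r}$ for $r=1,4$. Taking $r=1$, we obtain
\begin{equation}\label{H1}
 \|U(t)\|_{\cH^1}\lesssim e^{-t/4}\|U(0)\|_{\cH^1}.
\end{equation}
Taking $r=4$ and using the Kato-Ponce commutator estimate as in~\cite[Section 2.1]{AM1}, we find that the $\cH^4$ norm grows at most exponentially. So an $\cH^4$ solution cannot break down while it is admissible.

\subsection{The initial data}

\begin{lemma}\label{lem:data}
For every small pair $f\in\cB$ of TT tensors, \eqref{constr} has a unique small solution $U=\cG(f)\in\cB$ with $\Pi U=f$. We have $\|\cG(f)\|_\cB\lesssim\|f\|_\cB$, and $\cG(f)\in\cH^4$ if $f\in\cH^4$. Moreover,
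\[
 \|\cG(f)-\cG(\tilde f)\|_{\cH^{1/2+\kappa}}\lesssim\|f-\tilde f\|_{\cH^{1/2+\kappa}}.
\]
\end{lemma}

\begin{proof}
By~\eqref{ric}, the conditions~\eqref{constr} are schematically
\begin{align*}
 \dv u-\tfrac12\nabla\tr u&=u\nabla u,&(\Delta-4)\tr u&=\nabla(u\nabla u)+(\partial U)^2+u^2,\\
 \tr p&=up,&\dv p&=\nabla(up)+p\nabla u,
\end{align*}
with coefficients that are smooth functions of $u$. The metric $\gamma$ has no conformal Killing fields. By York's decomposition~\cite{Yo}, $(1-\Pi)h$ is therefore recovered from $\dv h$ and $\tr h$ by pseudodifferential operators of orders $-1$ and $0$. So the problem is equivalent to
\[
 U=f+\mathcal K_1(u\,\partial U)+\mathcal K_2((\partial U)^2+u^2),
\]
where $\mathcal K_i\colon H^{r-i}\to\cH^r$, and likewise on Besov spaces.

Since $B^\sigma_8$ is an algebra, the right-hand side is a contraction on a small ball of $\cB$. Its nonlinear part is bounded in $\cH^4$ by $C\|U\|_\cB\|U\|_{\cH^4}$, so the iterates stay bounded in $\cH^4$ if $f\in\cH^4$. Finally, the proof of~\eqref{P2} shows that $B^\sigma_8\cdot H^{\kappa-1/2}\subset H^{\kappa-1/2}$, because $\kappa>\frac32-s$. This gives the Lipschitz estimate.
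\end{proof}

\section{The ``deterministic'' difference estimates}

In this section $\bU$ and $\tilde\bU$ are admissible, $V=U-\tilde U$, and $\delta$ denotes the difference of a quantity for the two solutions. We collect the quantities to be compared in
\[
 O_1=(y,\ g^{-1},\ ng^{-1},\ F_1),\qquad O_2=(z,\ F_2,\ F_4).
\]
They are bounded in $B^s_8$ and $B^\sigma_8$, respectively.

\begin{lemma}[Fixed time estimate]\label{lem:fixed}
Let $\bU,\tilde\bU$ solve \eqref{sys}(b), with $\|U\|_\cB,\|\tilde U\|_\cB\le\beta\le\eta$. If $A\ge\|V\|_\cX+J^{-2\sigma}$, then
\[
 K^{\sigma+1}\|P_K\delta E\|_2+K^\sigma\|P_K\delta F_1\|_2+K^{\sigma-1}\|P_K\delta(F_2,F_4)\|_2\lesssim\beta\rho_KA.
\]
Consequently, $\|\delta O_1\|_{B^\sigma_2}+\|\delta O_2\|_{B^{\sigma-1}_2}\lesssim DA$.
\end{lemma}

\begin{proof}
Let $|a|_r=\sup_K\rho_K^{-1}K^r\|P_Ka\|_2$. This is equivalent to the norm of a weighted sum of $B^r_2$ and $B^{r+1/8}_2$. Hence multiplication by $C^1$ functions is bounded in it for $r=\sigma$ and $r=\sigma-1$.

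The difference of an expression~\eqref{form} has three kinds of terms. The term $\Phi_1\delta z$ is bounded by $|\delta z|_{\sigma-1}$. The terms $\Phi_2(\partial U,\partial V)$ are $O(\beta A)$ by~\eqref{P2}. The remaining terms are pointwise $O(|\delta y|)$, so their $|\cdot|_{\sigma-1}$ norm is $\lesssim D^{-1}\|\delta y\|_2\lesssim|\delta y|_\sigma$.

Since $F_3$ vanishes to second order, we get
\[
 |\delta E|_{\sigma+1}\lesssim|\delta F_3|_{\sigma-1}\lesssim\beta(A+|\delta E|_{\sigma+1}).
\]
This proves the bound for $\delta E$. The other bounds follow, because $F_1,F_2,F_4$ have no terms linear in $U$.
\end{proof}

Let $V_K=P_KV$ and $\cA_K=\cA[P_{\le K}\bU]$. For $\Theta=(\vartheta,Y)$ define
\[
 \cR_\Theta(h,q)=\bigl(\vartheta q+Y\cdot\nabla h,\ \nabla_a(\vartheta\tilde g^{ab}\nabla_bh+Y^aq)\bigr).
\]
Subtracting the two equations \eqref{sys}(a) gives
\[
 (\pt-\cA[\bU])V=\cR_{(\delta\nu,\delta X)}\tilde U+\bigl(0,\nabla_a(n\,\delta g^{ab}\nabla_b\tilde u)\bigr)+\delta(F_1,F_2).
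\]
The coefficients of $\cA[\bU]-\cA_K$ are $O(\beta/K)$, with gradients $O(\beta)$. So \eqref{P1}, \eqref{P3} and Lemma~\ref{lem:fixed} yield
\begin{equation}\label{diff}
 \bigl\|(\pt-\cA_K)V_K-P_K\cR_{(\delta\nu,\delta X)}\tilde U\bigr\|_K\lesssim\beta\rho_KA,\qquad \|\cR_\Theta\tilde U\|_\cX\lesssim\beta\|\Theta\|_{B^\sigma_2}.
\end{equation}

\begin{proposition}[The case $s=\frac32$]\label{prop:unique}
If $s=\frac32$, then $\sup_t\|V(t)\|_\cX\lesssim\|V(0)\|_\cX^{1/2}$.
\end{proposition}

\begin{proof}
Now $D=\log J$. By~\eqref{diff} and Lemma~\ref{lem:energy}, the function $A(t)=\|V(t)\|_\cX+J^{-1}$ satisfies $A(t)\lesssim A(0)+\log J\int_0^t\beta A\,dt'$. Hence $A(t)\lesssim J^{1/2}A(0)$ if $\eta$ is small. Take $J=\|V(0)\|_\cX^{-1}$, or let $J\to\infty$ if $V(0)=0$.
\end{proof}

From now on we fix
\[
 J=\la^4,\qquad N=\la^{\kappa/100},\qquad T\le16\log\la .
\]
Then $D\le N^{1/8}$ and $J^{-2\sigma}\le\la^{-3}$. The \emph{record} of an admissible solution on $[0,T]$ is the list
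\[
 P_{\le2N^{10}}U(t_i),\qquad \int_0^{t_i}P_{\le N}E\,dt,\qquad t_i=iN^{-30}\in[0,T].
\]
It has $O(N^{30}\log\la)$ entries. Each is a bounded vector in a space of dimension $O(N^{30})$. We can therefore partition the admissible solutions into at most $\exp(\la^\kappa)$ \emph{cells}, such that within a cell corresponding entries differ by at most $\la^{-10}$ in $L^2$.

\begin{proposition}[Lipschitz estimate in a cell]\label{prop:cell}
If $\bU$ and $\tilde\bU$ lie in the same cell, then
\[
 \sup_{t\le T}\|V(t)\|_\cX\lesssim\|V(0)\|_\cX+\la^{-3}.
\]
\end{proposition}

\begin{proof}
Let $A=\sup_{t\le T}\|V(t)\|_\cX+\la^{-3}$. We distinguish three frequency ranges.

\medskip\noindent{\it Case 1: $K>A^{-1}$.} Admissibility gives $\|V_K\|_K\lesssim\eta K^{-1}\le\eta A$.

\medskip\noindent{\it Case 2: $K\le N^{10}$.} By~\eqref{diff} we have $\|\pt V_K\|_K\lesssim N^{10}A$. Comparing with the preceding time $t_i$, we obtain $\|V_K\|_K\lesssim N^{-20}A$.

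\medskip\noindent{\it Case 3: $N^{10}<K\le A^{-1}$.} Let $\Theta=\int_0^tP_{\le N}(\delta\nu,\delta X)\,dt'$. By Lemma~\ref{lem:fixed}, Bernstein's inequality and the argument of Case 2,
\begin{equation}\label{Theta}
 \|\pt\Theta\|_{C^3}\lesssim N^4A,\qquad \|\Theta\|_{C^3}\lesssim N^{-2}A .
\end{equation}
Since $\rho_{K'}\lesssim1$ for $K'\gtrsim N$, we may replace $(\delta\nu,\delta X)$ by $\pt\Theta$ in~\eqref{diff}, with an error $O(\beta A)$.

Let $\cR^K_\Theta$ be $\cR_\Theta$ with $\tilde g$ replaced by $P_{\le K}\tilde g$, and let $\tilde U_K=P_K\tilde U$. By~\eqref{P4},
\[
 \|P_K\cR_{\pt\Theta}\tilde U-\cR^K_{\pt\Theta}\tilde U_K\|_K\lesssim\beta K^{-1}N^4A\le\beta A .
\]
Thus $\|(\pt-\cA_K)V_K-\cR^K_{\pt\Theta}\tilde U_K\|_K\lesssim\beta A$. We remove the remaining source by subtracting $Z=\cR^K_\Theta\tilde U_K$. This satisfies $Z(0)=0$ and $\|Z\|_K\lesssim\beta\|\Theta\|_{C^3}$, also in the corresponding $L^8$ based norm.

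Let $\tilde\cA_K=\cA[P_{\le K}\tilde\bU]$. By~\eqref{P4}, $\|(\pt-\tilde\cA_K)\tilde U_K\|_{\cH^2}\lesssim\beta K^{2-s}$. The principal symbols of $\cR^K_\Theta$ and $\tilde\cA_K$ commute, since both are combinations of the identity and the same $2\times2$ matrix. For $j\geq1$, the $j$-th spatial derivatives of the truncated coefficients are $O(K^{j-1})$, and those of $P_{\le K}\pt\tilde g$ are $O(K^j)$. Hence
\[
 \|(\pt-\tilde\cA_K)Z-\cR^K_{\pt\Theta}\tilde U_K\|_K\lesssim\beta\|\Theta\|_{C^3}\lesssim\beta A .
\]
By Lemma~\ref{lem:fixed}, the coefficients of $\cA_K-\tilde\cA_K$ are $O(DA)$ in $L^{8/3}$, with gradients $O(KDA)$. Using $KA\le1$ and~\eqref{Theta}, we get
\[
 \|(\cA_K-\tilde\cA_K)Z\|_K\lesssim KDA\,\beta\|\Theta\|_{C^3}\lesssim\beta A .
\]
Altogether $\|(\pt-\cA_K)(V_K-Z)\|_K\lesssim\beta A$, and Lemma~\ref{lem:energy} gives $\|V_K\|_K\lesssim\|V(0)\|_\cX+\eta A$.

\medskip
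The three cases show that $A\lesssim\|V(0)\|_\cX+\la^{-3}+(\eta+N^{-20})A$. The last term can be absorbed.
\end{proof}

\section{The adapted linear evolution}

Fix a dyadic $L\sim\la^{1-\kappa}$, and a reference solution $\bU'$ that is of class $\cH^4$ and admissible on $[0,T]$. We say that another such solution $\bU$ is \emph{close} to $\bU'$ if for all $K$ and all $t\le T$
\begin{equation}\label{close}
 \|P_K(O_1-O_1')\|_8+K^{-1}\|P_K(O_2-O_2')\|_8\le K\la^{-5/2+10\kappa}.
\end{equation}
For $K>\la$ this follows from admissibility. Let $\cI$ be the set of dyadic $K\in[\la^{1-\kappa/2},\la^{1+\kappa/2}]$, and let
\[
 \alpha_K=\min(K/\la,\la/K)^{20/\kappa}.
\]
The main result of this section says that, near $\bU'$, the frequency $\la$ part of a solution is almost a linear function of its data.

\begin{proposition}\label{prop:linear}
There is a linear operator $\cT$, depending only on $\bU'$, $\la$ and $T$, with range at frequencies $\sim\la$, such that
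\[
 \|\cT f\|_{\cH^1}\lesssim e^{-T/4}\sum_{K\in\cI}\alpha_K\|P_Kf\|_{\cH^1},
\]
and such that every $\bU$ close to $\bU'$ satisfies
\[
 \|P_\la U(T)-\cT\,\Pi U(0)\|_{\cH^1}\lessapprox\la^{-5/3}.
\]
\end{proposition}

\subsection{The linearized system}
Let $\bU^\flat=P_{\le L}\bU'$ and $\cA^\flat=\cA[\bU^\flat]$, and let $\mathcal S(t,t')$ be the propagator of $\cA^\flat$. Write \eqref{sys} as $\cE(\bU)=0$, where $\cE=(\cE_a,\cE_b,\cE_c,\cE_d)$ is the left side minus the right side and $E$ is independent of $U$. Let $\cE^\flat$ be the linearization of $\cE$ at $\bU^\flat$. All its coefficients satisfy the hypothesis of~\eqref{local} for $K\in\cI$. Note also that $K^{-1}\le\beta(t)$ for $K\in\cI$ and $t\le T$.

Let $\pi(g,\xi)$ be the $g$-orthogonal projection onto the symmetric tensors $h$ with $g^{ij}\xi_ih_{jk}=0$ and $\tr_gh=0$. Then $|\xi|_g^4\pi(g,\xi)$ is a polynomial in $\xi$. Let $\cD$ be the differential operator obtained from it by putting $g=g^\flat$ and $\xi=\nabla$, and let $\cD_K=K^{-4}\cD P_K$. We let $\cD_K$ act on both components of a pair.

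For $K\in\cI$ we have
\begin{equation}\label{commD}
 \|[\pt-\cA^\flat,\cD_K]\|_{\cH^1\to\cH^1}\lesssim\beta .
\end{equation}
Indeed, the principal part of $\cA^\flat$ is scalar in the tensor indices, and the first derivatives of the coefficients are $O(\beta)$. If $\bU^\flat=0$, the coefficients are parallel, and the commutator consists of lower order terms of relative size $K^{-1}$.

For a function $\bW=(W,W_E)$ of time, with $W=(h,q)$, we define
\begin{multline*}
 \mathsf r(t)^2=\la^{-20}\|\bW\|_{\cH^1\times H^1}^2+\sum_{K\in\cI}\Bigl(\|P_K\cE^\flat_c\bW\|_2^2+\|P_K(\cE^\flat_b\bW,\cE^\flat_d\bW)\|_{H^{-1}}^2\\
 +\Bigl\|\int_0^t\mathcal S(t,t')\cD_K\cE^\flat_a\bW\,dt'\Bigr\|_{\cH^1}^2\Bigr).
\end{multline*}

\begin{lemma}\label{lem:apriori}
For every $\bW\in C([0,T];\cH^1\times H^1)$ with $\pt W\in C([0,T];\cH^0)$,
\[
 \|P_\la W(T)\|_{\cH^1}\lesssim e^{-T/4}\Bigl(\sum_{K\in\cI}\alpha_K^2\|P_K\Pi W(0)\|_{\cH^1}^2\Bigr)^{1/2}+\mathsf r(0)+\mathsf r(T)+\|\mathsf r\|_{L^2(0,T)}.
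\]
\end{lemma}

\begin{proof}
Let $e(t)=\max_{K\in\cI}\alpha_K\|P_K\bW\|_{\cH^1\times H^1}$. By~\eqref{local}, the equations at frequency $K$ involve only $\tilde P_K\bW$, up to negligible errors. Since $\alpha_K\lesssim\la^{-10}$ near the ends of $\cI$, we have $\alpha_K\|\tilde P_K\bW\|_{\cH^1\times H^1}\lesssim e+\mathsf r$.

The operator $\cE^\flat_b$ differs from $\mathcal P$ by terms with coefficients $O(\beta)$. Therefore
\begin{equation}\label{WE}
 \alpha_K\|\tilde P_KW_E\|_{H^1}\lesssim\beta e+\mathsf r .
\end{equation}
In the same way, $\cE^\flat_c$ and $\cE^\flat_d$ give
\[
 \alpha_K\bigl(\|\cC_\gamma P_Kh\|_2+K^{-1}\|\cC_\gamma P_Kq\|_2\bigr)\lesssim\beta e+\mathsf r .
\]
The kernel of the symbol of $\cC_\gamma$ is the range of $\pi(\gamma,\xi)$. So $(\cD,\cC_\gamma)$ and $(\Pi,\cC_\gamma)$ have injective symbols. Applying the elliptic estimates and absorbing $\beta e$, we get
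\begin{equation}\label{recover}
 e\lesssim\max_{K\in\cI}\alpha_K\|\cD_KW\|_{\cH^1}+\mathsf r,\qquad e\lesssim\max_{K\in\cI}\alpha_K\|P_K\Pi W\|_{\cH^1}+\mathsf r .
\end{equation}

Next consider $(\pt-\cA^\flat)W-\cE^\flat_a\bW$ at frequency $K$, in $\cH^1$. Its terms involving $W$ have coefficients $O(\beta)$, and are bounded by $\beta\|\tilde P_KW\|_{\cH^1}$. Its terms involving $W_E=(W_\nu,W_X,W_\varphi)$ are bounded by $\|\tilde P_KW_E\|_{H^1}$, with the exception of
\[
 \bigl(g^\flat_{aj}\nabla_iW_X^a+g^\flat_{ia}\nabla_jW_X^a,\ 2\nabla^2W_\nu\bigr).
\]
The symbols of these two terms have the form $\xi_iY_j+\xi_jY_i$, and are annihilated by $\pi(g^\flat,\xi)$. After applying $\cD_K$, they too are bounded by $\|\tilde P_KW_E\|_{H^1}$. Together with \eqref{commD} and \eqref{WE}, this shows
\[
 \alpha_K\|(\pt-\cA^\flat)\cD_KW-\cD_K\cE^\flat_a\bW\|_{\cH^1}\lesssim\beta e+\mathsf r .
\]
By Duhamel's formula, Lemma~\ref{lem:energy} and~\eqref{recover},
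\[
 e(t)\lesssim e^{-t/4}e(0)+\mathsf r(t)+\int_0^te^{-(t-t')/4}(\beta e+\mathsf r)\,dt'.
\]
We conclude by Gronwall's inequality and the second estimate in~\eqref{recover} at $t=0$.
\end{proof}

\subsection{The error estimate}
We need a trilinear estimate, whose proof is postponed to Section~\ref{sec:multi}. Fix an admissible solution $\bU$. Let $(a,b)$ be a pair of symmetric two-tensors, depending on time, with spectrum in $[K/2,2K]$. Set $|(a,b)|_r=\|a\|_r+K^{-1}\|b\|_r$. We call $(a,b)$ a \emph{wave} of frequency $K$ and size $A$ in $L^r$ if at each time
\[
 |(a,b)|_r+\bigl|(\pt a-nb-X\cdot\nabla a,\ \pt b-ng^{ij}\nabla_i\nabla_ja-X\cdot\nabla b)\bigr|_r+|(\cC_ga,\cC_gb)|_r\le A .
\]
We allow contravariant tensors as well, for which $\cC_ga=(\nabla_ia^{ik},g_{ij}\nabla_ka^{ij})$.

Given three waves, a \emph{cubic expression} is a complete $g$-contraction of one of two types. The first type is $a_1\otimes a_2\otimes a_3$ with two derivatives, falling on the factors $i$ and $j$. The second type is $b_i\otimes b_j\otimes a_k$, where $\{i,j,k\}=\{1,2,3\}$. In both cases its \emph{weight} is $K_iK_j$.

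\begin{proposition}[Core trilinear estimate]\label{prop:tri}
Let $(a_i,b_i)$ be waves of frequency $K_i\ge2$ and size $A_i$ in $L^{r_i}$, where $(r_1,r_2,r_3)$ is a permutation of $(2,4,4)$. Let $\mathsf C$ be a cubic expression of weight $w$, and let $K_{\min}=\min K_i$. Then
\[
 \Bigl|\int_0^t\!\int_\Sigma n\,\mathsf C\Bigr|\lesssim(1+t)\,w\,K_{\min}^{-2/3}\log K_{\min}\,A_1A_2A_3 .
\]
\end{proposition}

\begin{lemma}\label{lem:error}
If $\bU$ is close to $\bU'$, then $\bW=\bU-\bU^\flat$ satisfies $\mathsf r(t)\lessapprox\la^{-5/3}$ for all $t\le T$.
\end{lemma}

\begin{proof}
{\it Step 1: Taylor expansion.}
We have $\bW=P_{\le L}(\bU-\bU')+P_{>L}\bU$. Write $W_y$ and $W_z$ for the corresponding increments of $y$ and $z$. By~\eqref{close} and admissibility,
\begin{equation}\label{Wsize}
 \|W_E\|_8\lessapprox\la^{-5/2},\quad \|W_y\|_8\lessapprox\la^{-3/2},\quad \|W_z\|_8\lessapprox\la^{-1/2},\quad \|W_y\|_\infty\lessapprox\la^{-1}.
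\end{equation}
Since $\cE(\bU)=0$, the quantity $\cE^\flat\bW$ is the sum of $-\cE(\bU^\flat)$ and a Taylor remainder. The first term is $O(\la^{-\infty})$ at the frequencies in $\cI$, by~\eqref{local}.

The Taylor remainder of an expression~\eqref{form} is
\[
 \Phi_2(y)(\partial W,\partial W)+O\bigl(|W_y|(|W_y|+|W_z|)\bigr).
\]
By~\eqref{Wsize}, its two parts are $\lessapprox\la^{-1}$ and $\lessapprox\la^{-2}$ in $L^2$. The remainders of the products $g^{-1}\partial U$ in (c) and (d) are $\lessapprox\la^{-2}$ in $L^2$. Hence the terms of $\mathsf r$ involving $\cE^\flat_b,\cE^\flat_c,\cE^\flat_d$ are $\lessapprox\la^{-2}$.

In (a), the remainders of $np$, $X\cdot\nabla u$, $F_1$ and $Xp$ are $\lessapprox\la^{-3}$ in $L^2$. The remainder of $ng^{ab}\nabla_bu$ is $-nh^{ab}\nabla_bh$, with indices raised by $g$, up to an error of the same size. So for $K\in\cI$,
\[
 \|\cD_K\cE^\flat_a\bW-(0,\cD_K\cQ)\|_{\cH^1}\lessapprox\la^{-2},\qquad \cQ=n\cQ_g(\partial W,\partial W)-\nabla_a(nh^{ab}\nabla_bh).
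\]
It remains to estimate $\int_0^t\mathcal S(t,t')(0,\cD_K\cQ)\,dt'$ in $\cH^1$. By duality, it suffices to show that
\begin{equation}\label{goal}
 \Bigl|\int_0^t\langle\cQ,\cD_K^{\mathsf T}\psi_2\rangle\,dt'\Bigr|\lessapprox\la^{-5/3}.
\end{equation}
Here $\mathsf T$ denotes the transpose, and $(\psi_1,\psi_2)$ is a bounded solution in $H^{-1}\times L^2$ of the transposed equation of $\pt-\cA^\flat$.

\medskip\noindent{\it Step 2: The test function is a wave.}
The pair $(\psi_2,-\psi_1)$ solves a system with the same principal part as $\pt-\cA^\flat$. By the transpose of~\eqref{commD}, the pair $\cD_K^{\mathsf T}(\psi_2,-\psi_1)$ satisfies the evolution part of the definition of a wave of size $O(1)$ in $L^2$, relative to $\bU^\flat$. The symbol of $\cD^{\mathsf T}$ takes values in the transverse-traceless tensors for $g^\flat$, so the last condition holds as well. Passing from $\bU^\flat$ to $\bU$ costs $K\|W_y\|_\infty\lessapprox1$. We obtain a wave of frequency $K$ and size $\lessapprox1$ in $L^2$.

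\medskip\noindent{\it Step 3: The pieces of $W$ are waves.}
Write $W=\sum W_{K'}$, where $W_{K'}=P_{K'}(U-U')$ for $K'\le L$ and $W_{K'}=P_{K'}U$ for $K'>L$. We claim that, for $K'\geq2$, $W_{K'}$ is a wave of size $\lessapprox m_{K'}$ in $L^4$, where
\[
 m_{K'}=\la^{-2}+K'\la^{-5/2}\quad(K'\le L),\qquad m_{K'}=K'^{-s}\quad(K'>L).
\]
For $K'>L$, apply $P_{K'}$ to (a), (c) and (d). The right-hand sides belong to $B^s_8$ or $B^\sigma_8$, and the commutators are bounded by~\eqref{P4}.

For $K'\le L$, apply $P_{K'}$ to the differences of these equations. The differences of $F_1$, $\nabla\varphi$, $F_2$ and $F_4$ are bounded by~\eqref{close}. The other errors are
\[
 [P_{K'},c]\,\partial(U-U')\qquad\text{and}\qquad P_{K'}\bigl((c-c')\partial U'\bigr),
\]
where $c$ is one of $n,X,g^{-1},ng^{-1}$. In the equations for $p$ they carry one more derivative. By \eqref{P4}, \eqref{P5} and \eqref{close}, both errors are
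\[
 \lessapprox K'\la^{-5/2}+\sum_{K''\ge K'}K''^{1-s}\min(K''\la^{-5/2},K''^{-s})\lessapprox m_{K'}
\]
in $L^4$. This proves the claim.

\medskip\noindent{\it Step 4: Summation.}
We integrate by parts in the second term of $\cQ$. Then the integral in~\eqref{goal} is a sum of cubic expressions in $W_{K_1}$, $W_{K_2}$ and the test wave, with $K_1\le K_2$. Their weights are $\lessapprox(K_1+\la)K_2$, and
\[
 \sum_{K_2\ge K_1}K_2m_{K_2}\lessapprox(K_1+\la)^{1-s}.
\]
By Proposition~\ref{prop:tri}, the terms with $K_1\ge\la^{1/3}$ contribute
\[
 \lessapprox\sum_{K_1\ge\la^{1/3}}(K_1+\la)^{2-s}\,m_{K_1}\min(K_1,\la)^{-2/3}\lessapprox\la^{-5/3}.
\]
For $K_1<\la^{1/3}$ we use H\"older's inequality and~\eqref{close} instead. These terms contribute $\lessapprox\la^{1/2}\cdot\la^{1/3}\la^{-5/2}=\la^{-5/3}$. This proves~\eqref{goal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
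To each $\bW$ as in Lemma~\ref{lem:apriori} we associate two vectors. The first is
\[
 x_1=e^{-T/4}\bigl(\alpha_KP_K\Pi W(0)\bigr)_{K\in\cI}.
\]
The second, $x_2$, is the list of the tensors whose norms make up $\mathsf r(0)$, $\mathsf r(T)$ and $\|\mathsf r\|_{L^2}$. Both lie in Hilbert spaces and depend linearly on $\bW$.

By Lemma~\ref{lem:apriori}, the map $(x_1,x_2)\mapsto P_\la W(T)$ is well-defined and bounded on the subspace of all such pairs. Extend it by continuity, and by zero on the orthogonal complement. This gives bounded operators $\cT_1,\cT_2$ with values in the range of $P_\la$ such that
\[
 P_\la W(T)=\cT_1x_1+\cT_2x_2 .
\]
They depend only on $\bU'$, $\la$ and $T$.

Now take $\bW=\bU-\bU^\flat$. Then $P_KW=P_KU$ for $K\in\cI$, and $\|x_2\|\lessapprox\la^{-5/3}$ by Lemma~\ref{lem:error}. So $\cT f=e^{-T/4}\cT_1(\alpha_KP_Kf)_{K\in\cI}$ has the required properties.
\end{proof}

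\section{Proof of Theorem~\ref{thm:main}}

\noindent{\it Step 1: One frequency and one time.}
Fix a dyadic $\la\ge\varepsilon^{-1/8}$ and a time $T\in[0,16\log\la]$ that is a multiple of $\la^{-10}$. Let $\mathcal M$ be either a single dyadic number less than $4\la^4$, or the set of all dyadic $M\ge4\la^4$.

We claim that there is an event of probability at most $\exp(-\la^\kappa)$ outside of which the following holds. If $\Omega_0$ occurs, $M\in\mathcal M$, and $U^M$ is admissible on $[0,T]$, then
\begin{equation}\label{claim}
 \|P_\la U^M(T)\|_\cB\le C\varepsilon e^{-T/4}+\la^{-1/30}.
\end{equation}
The failure of this statement is a Borel event, because each $U^M$ depends continuously on finitely many Gaussians. By Fubini's theorem we may therefore fix the Gaussians with $\mu_j\le L$. Let $\zeta$ be the vector of those with $L<\mu_j\le2\la^4$.

Let $S$ be the set of pairs consisting of a value of all the remaining Gaussians and a number $M\in\mathcal M$, such that $\Omega_0$ occurs and $U^M$ is admissible on $[0,T]$. We partition $S$ according to the cell of $U^M$, and consider one part $S_0$.

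For two elements of $S_0$, \eqref{data} and Lemma~\ref{lem:data} give
\[
 \|V(0)\|_\cX\lesssim\|V(0)\|_{\cH^{1/2+\kappa}}\lesssim L^{-s-1+\kappa}|\zeta-\tilde\zeta|+\la^{-3}.
\]
The last term accounts for the frequencies above $2\la^4$. Let $\Phi$ be a component of $K^{-1}P_KO_1(t,x)$ or $K^{-2}P_KO_2(t,x)$, where $K\le\la$ and $t\le T$. By Proposition~\ref{prop:cell}, Lemma~\ref{lem:fixed} and Bernstein's inequality,
\[
 |\Phi-\tilde\Phi|\le\la^{-5/2+4\kappa}\bigl(|\zeta-\tilde\zeta|+1\bigr).
\]
We apply Lemma~\ref{lem:conc} with $R=\la^\kappa$ to each such $\Phi$, with $(t,x)$ in a $\la^{-10}$-net. Let $Z$ be the union of the exceptional sets. Its measure is at most $\la^C\exp(-\la^{2\kappa}/2)$.

Each $\Phi$ differs from its value at a nearby point of the net by $O(\la^{-5/2})$. In space this follows from Bernstein's inequality. In time it follows from $\|\pt U\|_\cX\lesssim1$ and Lemma~\ref{lem:fixed}, applied to two time slices of the same solution. Consequently, any two elements of $S_0$ with $\zeta,\tilde\zeta\notin Z$ are close in the sense of~\eqref{close}.

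If there is no element with $\zeta\notin Z$, we are done with $S_0$. Otherwise we fix one as the reference solution $\bU'$, and let $\cT$ be the operator from Proposition~\ref{prop:linear}. This operator is now deterministic. The function
\[
 \cT\,\Pi U^M(0)=\cT P_{\le M}f^\omega
\]
is linear in $\zeta$, and it is the same for all $M\in\mathcal M$. As a map into $\cH^1$, its norm is
\[
 \lesssim\varepsilon e^{-T/4}\sum_{K\in\cI}\alpha_KK^{-s-1/2}\lesssim\varepsilon e^{-T/4}\la^{-s-1/2}.
\]
By Lemma~\ref{lem:gauss}, its $\cB$ norm is $\lesssim\varepsilon e^{-T/4}$ outside a set of measure $2\exp(-\la^{3/4})$.

By Bernstein's inequality, the error in Proposition~\ref{prop:linear} has $\cB$ norm
\[
 \lessapprox\la^{13/8}\la^{-5/3}=\la^{-1/24}.
\]
This is at most $\la^{-1/30}$ if $\kappa$ is small. So \eqref{claim} holds on $S_0$ outside the two exceptional sets. A union bound over the at most $\exp(\la^\kappa)$ cells proves the claim.

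\medskip\noindent{\it Step 2: Proof of (i).}
For each $\la$ there are at most $\la^{11}$ choices of $T$ and $\mathcal M$. We remove $\Omega_0^c$ and all the events from Step 1. Their total probability is at most $\exp(-\varepsilon^{-c_*})$, if $c_*$ and $\varepsilon_*$ are small.

On the remaining event, let $U^M$ be admissible on $[0,t]$, and let $\la\ge1$ be any dyadic number. By Lemma~\ref{lem:data}, \eqref{H1} and Bernstein's inequality,
\[
 \|P_\la U^M(t)\|_\cB\lesssim\la^2\varepsilon^{1/2}e^{-t/4}.
\]
This is $\lesssim\varepsilon^{1/4}e^{-t/8}$ if $\la<\varepsilon^{-1/8}$ or $t>16\log\la$.

In the remaining case, let $T\le t$ be the preceding multiple of $\la^{-10}$. We use \eqref{claim}, together with $\|\pt P_\la U^M\|_\cB\lesssim\la$ and $e^{t/1000}\le\la^{2/125}$. This gives
\[
 \|P_\la U^M(t)\|_\cB\lesssim(\varepsilon+\la^{-1/100})e^{-t/1000}.
\]
In all cases we obtain $\|U^M(t)\|_\cB\lesssim\varepsilon^{1/800}e^{-t/1000}$, which is less than $\frac12\beta(t)$.

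The $\cB$ norm of an $\cH^4$ solution is continuous in time, and such a solution can be continued while it is admissible. A continuity argument now proves (i).

\medskip\noindent{\it Step 3: Proof of (ii) and (iii).}
The functions $U^M$ satisfy~\eqref{decay}, and $\pt U^M$ is bounded in $\cX$. By the Arzel\`a-Ascoli theorem, a subsequence converges in $C^1\times C^0$, uniformly in $t\ge0$. By Lemma~\ref{lem:fixed} with $J$ large, \eqref{Ebound} and interpolation, the corresponding $E^M$ converge in $C^2$. We can therefore pass to the limit in~\eqref{sys} and in~\eqref{decay}. By Lemma~\ref{lem:data}, the initial data converge to $\cG(f^\omega)$. This proves (ii).

If $s=\frac32$, Proposition~\ref{prop:unique} shows that there is only one admissible solution with these data. In particular, all subsequential limits agree. This proves (iii). \qed

\section{Multilinear estimates}\label{sec:multi}

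It remains to prove Proposition~\ref{prop:tri}. The only information used about $\bU$ is that $g$ is Lipschitz in space-time, and that $n$ and $X$ are Lipschitz in space.

\subsection{The null structure}

\begin{lemma}\label{lem:null}
In Euclidean $\mathbb R^3$, let $\xi_1,\xi_2,\xi_3$ be unit vectors that make angles at most $\theta$ with a common line. Let $S_i$ be symmetric traceless matrices with $|S_i|\le1$ and $S_i\xi_i=0$. Then every complete contraction of $S_1\otimes S_2\otimes S_3$, or of $\xi_i\otimes\xi_j\otimes S_1\otimes S_2\otimes S_3$, is $O(\theta^2)$.
\end{lemma}

\begin{proof}
We have $S_k\xi_i=O(\theta)$ and $S_k(\xi_i,\xi_j)=O(\theta^2)$. This covers every contraction in which $\xi_i$ and $\xi_j$ are not contracted with each other. Since $\tr S_k=0$, only $\tr(S_1S_2S_3)$ remains.

Take the common line as the third axis. Then $S_k$ consists of a $2\times2$ block $B_k$, off-diagonal entries $O(\theta)$, and a corner entry $O(\theta^2)$. Also $\tr B_k=O(\theta^2)$. Hence $\tr(S_1S_2S_3)=\tr(B_1B_2B_3)+O(\theta^2)$. The product of two symmetric traceless $2\times2$ matrices is a multiple of the identity plus an antisymmetric matrix. So the trace of a product of three such matrices vanishes.
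\end{proof}

\subsection{Proof of the core trilinear estimate}
We may assume $K_1\le K_2\le K_3$ and $A_i=1$, and we divide the cubic expression by its weight. We may also assume that $K_1$ is large.

\medskip\noindent{\it Step 1: Localization.}
By a partition of unity we pass to a coordinate chart, and extend the coefficients to $\mathbb R^3$. We absorb the volume density into one of the waves, replace $\nabla$ by $\partial$, and truncate the $i$-th wave to Euclidean frequencies $\sim K_i$. These operations preserve the wave bounds, and change the spatial integral by $O(K_1^{-1})$. With $\ba_i=(a_i,b_i/K_i)$ we then have
\begin{equation}\label{wave}
 \pt\ba_i=X\cdot\partial\ba_i+nH_i(g,D_x)\ba_i+O_{L^{r_i}}(1),\qquad H_i(g,\xi)=\begin{pmatrix}0&K_i\\-|\xi|_g^2/K_i&0\end{pmatrix}.
\end{equation}
For a symbol $m(x,\xi_1,\xi_2,\xi_3)$ with values in trilinear forms, let
\[
 I[m]=\int\!\!\iiint e^{ix\cdot(\xi_1+\xi_2+\xi_3)}\,m\bigl(\hat\ba_1(\xi_1),\hat\ba_2(\xi_2),\hat\ba_3(\xi_3)\bigr)\,d\xi_1d\xi_2d\xi_3\,dx .
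\]
We have to bound the time integral of $I[nm_0]$. Here $m_0=m_0(g,\xi_1,\xi_2,\xi_3)$ is a smooth function of $g$ and the $\xi_i/K_i$.

Let $v$ range over a $\theta$-net of unit vectors. We call a family of symbols $m_v$ \emph{$\theta$-adapted} if two conditions hold.
\begin{itemize}
\item $m_v$ is supported where $|\xi_i|\sim K_i$ and $\angle(\xi_i,\pm v)\lesssim\theta$.
\item $m_v$ remains bounded, uniformly in $x$ and $v$, under repeated application of $K_i\,v\cdot\partial_{\xi_i}$ and $K_i\theta\,\partial_{\xi_i}$.
\end{itemize}
A Fourier series expansion on the boxes of size $K_i\times K_i\theta\times K_i\theta$ writes $m_v$ as a rapidly convergent sum of products $c(x)\prod_i\chi_{i,v}(\xi_i)$. The $\chi_{i,v}$ are modulated bump functions on these boxes.

Interpolating between $r=2$ and $r=\infty$ gives $\sum_v\|\chi_{i,v}(D_x)a\|_r^r\lesssim\|a\|_r^r$ for $r\ge2$. By H\"older's inequality in $x$ and $v$,
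\begin{equation}\label{adapted}
 \sum_v|I[m_v]|\lesssim\prod_i\|\ba_i\|_{r_i}.
\end{equation}
We also have the commutator bound
\begin{equation}\label{seccomm}
 \Bigl(\sum_v\|[\chi_{i,v}(D_x),c]a\|_r^r\Bigr)^{1/r}\lesssim(K_i\theta)^{-1}\|\partial c\|_\infty\|a\|_r ,
\end{equation}
with a constant that grows polynomially in the modulation. To see this, split $c$ at frequency $K_i\theta$. The high part is $O((K_i\theta)^{-1}\|\partial c\|_\infty)$ in $L^\infty$, so no cancellation is needed. For the low part, we may restrict $a$ to an enlarged box and use the kernel bound for the commutator.

\medskip\noindent{\it Step 2: Inserting the projections.}
The symbol $1-\pi(g,\xi)$ is the product of a smooth symbol of degree $-1$ and the symbol of $\cC_g$. By the definition of a wave, and by \eqref{adapted} and \eqref{seccomm} with $\theta=1$, we may therefore compose $m_0$ with $\pi(g,\xi_i)$ in each slot. The error is $O(K_1^{-1})$. Call the resulting symbol $m_1$.

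By Lemma~\ref{lem:null}, $m_1$ vanishes to second order on collinear triples, for every $g$. Let $\chi_v$ be a $\theta$-adapted family of cutoffs. Taylor's formula shows that $\theta^{-2}m_1\chi_v$ is $\theta$-adapted, and so are its derivatives in $g$.

\medskip\noindent{\it Step 3: Angular decomposition.}
Let $\theta_0\sim K_1^{-1/3}$ be dyadic. Let $\bar m$ be the truncation of $nm_1$ to $x$-frequencies $\ll K_1\theta_0$. Since $nm_1$ is Lipschitz in $x$, the symbol $nm_1-\bar m$ is $O(K_1^{-2/3})$.

Only frequencies with $|\xi_1+\xi_2+\xi_3|\ll K_1\theta_0$ contribute to $I[\bar m]$. For these we have $K_2\sim K_3\sim|\xi_1+\xi_2|$. Moreover, if the lines through $\xi_1$ and $\xi_2$ make an angle $\lesssim\theta$, where $\theta\ge\theta_0$, then $\xi_3$ makes an angle $\lesssim\theta$ with both.

We decompose dyadically in this angle, and then according to the direction of $\xi_1$. This gives $I[\bar m]=\sum_{\theta,v}I[\bar m\chi_{\theta,v}]$, with $\theta_0\le\theta\le1$ and $\theta$-adapted cutoffs $\chi_{\theta,v}$. On their supports $|\xi_1+\xi_2|\sim K_3$, and if $\theta>\theta_0$ then also $|\xi_1\wedge\xi_2|\sim K_1K_2\theta$. Replacing $\bar m$ by $nm_1$ again and using~\eqref{adapted}, we obtain
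\[
 I[nm_0]=\sum_{\theta,v}I[nm_1\chi_{\theta,v}]+O(K_1^{-2/3}\log K_1).
\]
By Step 2 and~\eqref{adapted}, the terms with $\theta=\theta_0$ contribute $O(\theta_0^2)=O(K_1^{-2/3})$.

\medskip\noindent{\it Step 4: The normal form.}
Let $\theta>\theta_0$. Let $\mathbb H$ be the sum of $H_1(g,\xi_1)$, $H_2(g,\xi_2)$ and $H_3(g,\xi_1+\xi_2)$, each acting on its own slot. Its eigenprojections are bounded symbols. Its eigenvalues are $i(\pm l_1\pm l_2\pm l_3)$, where
\[
 l_1=|\xi_1|_g,\qquad l_2=|\xi_2|_g,\qquad l_3=|\xi_1+\xi_2|_g .
\]
Heron's formula states that
\[
 (l_1+l_2+l_3)(-l_1+l_2+l_3)(l_1-l_2+l_3)(l_1+l_2-l_3)=4|\xi_1\wedge\xi_2|_g^2 .
\]
As symbols, the first two factors are $O(K_3)$ and the last two are $O(K_1)$. The right-hand side is elliptic of size $(K_1K_3\theta)^2$. Hence the reciprocal of each eigenvalue is $O((K_1\theta^2)^{-1})$, in the sense of adapted symbols that depend smoothly on $g$. Combining this with Step 2, we see that
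\[
 B_v=m_1\chi_{\theta,v}\mathbb H^{-1}
\]
is $K_1^{-1}$ times a $\theta$-adapted family, and so are its derivatives in $g$. Note that $B_v$ does not involve $n$ or $X$, whose time derivatives are not controlled.

We differentiate $I[B_v]$ in time, using~\eqref{wave} and the Fourier series expansion. The result is $I[nm_1\chi_{\theta,v}]$ plus errors of three types. The bounds below refer to the sum over $v$.
\begin{enumerate}
\item[(1)] The terms involving $\pt g$ or the errors in~\eqref{wave} are $O(K_1^{-1})$, by~\eqref{adapted}.
\item[(2)] Commuting the coefficients in~\eqref{wave} with the multipliers $\chi_{i,v}(D_x)$ costs $K_i(K_i\theta)^{-1}$, by~\eqref{seccomm}. These terms are $O(K_1^{-1}\theta^{-1})$.
\item[(3)] The transport terms produce the symbol $iX\cdot(\xi_1+\xi_2+\xi_3)B_v$. The difference $H_3(g,\xi_3)-H_3(g,\xi_1+\xi_2)$ is also $\xi_1+\xi_2+\xi_3$ times a bounded symbol. In both cases we integrate by parts in $x$. The derivative falls on Lipschitz coefficients, so these terms are $O(K_1^{-1})$.
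\end{enumerate}
The boundary terms in time are $O(K_1^{-1})$ by~\eqref{adapted}. Therefore
\[
 \Bigl|\int_0^t\sum_vI[nm_1\chi_{\theta,v}]\,dt'\Bigr|\lesssim(1+t)K_1^{-1}\theta^{-1}.
\]
The sum over $\theta>\theta_0$ is $O((1+t)K_1^{-2/3})$. This completes the proof of Proposition~\ref{prop:tri}. \qed

\end{document}
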